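\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\av}{\mathcal M}
\newcommand{\hh}{\mathfrak h}

\begin{document}

\title{Stable cavity collapse for the multi-d compressible Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every dimension $n\ge2$ and every adiabatic index $\gamma>1$ we exhibit an open set of smooth radial data, with a physical vacuum boundary, for which a central cavity collapses in finite time and no shock forms beforehand. We determine the rate of collapse. The speed of the interface has a finite limit if $\gamma<\frac n{n-1}$, and it diverges like an explicit power of a logarithm if $\gamma=\frac n{n-1}$. If $\gamma>\frac n{n-1}$, the flow converges to an analytic self-similar solution, and velocity and sound speed blow up at a rate that does not depend on the data.

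In three dimensions the result covers isentropic flow for all $1<\gamma\le\frac53$. In particular, self-similar cavity collapse of the type computed by Hunter is nonlinearly stable, in radial symmetry, for a monatomic gas. For general $\gamma$ the flows are non-isentropic. The proof reduces mode stability to a few explicit inequalities, which are verified by hand.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

\subsection{Setup and goal}
Let an ideal polytropic gas with adiabatic index $\gamma>1$ surround an empty ball of radius $r_0(t)$ in $\mathbb R^n$, $n\ge2$. With $m=n-1$, radial motion of the gas is governed by
\beq\label{euler}
\rho_t+(\rho u)_r+\tfrac mr\rho u=0,\qquad u_t+uu_r+\tfrac1\rho p_r=0,\qquad (\pa_t+u\pa_r)(p\rho^{-\gamma})=0
\eeq
for $r>r_0(t)$, together with the boundary conditions
\beq\label{bc}
p=0\quad\text{and}\quad \dot r_0=u\qquad\text{at } r=r_0(t).
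\eeq
Here $\rho$, $u$, $p$ are density, velocity and pressure, and $c=\sqrt{\gamma p/\rho}$ is the sound speed. The cavity \emph{collapses} at time $T$ if $r_0(t)\to0$ as $t\uparrow T$.

Self-similar solutions with $r_0\propto(T-t)^{1/\lambda}$, $\lambda>1$, were found numerically for isentropic flow by Hunter \cite{hun60,hun63}; see also \cite{bk,laz}. For $n=3$ Hunter's accelerating solutions appear when $\gamma>\frac32$. Jenssen and Tsikkou \cite{jt} gave a rigorous construction of non-isentropic ones. Kim \cite{kim} constructed smooth isentropic profiles for a range of $\gamma$, subject to a non-vanishing condition.

Such solutions are meant to describe the last stage of a collapse that starts from ordinary data. Their existence does not show that they do so. In \cite{jt}, for instance, $\lambda$ ranges over an interval and each value gives infinitely many flows, so the similarity ODEs alone predict no rate. Whether general flows approach a similarity solution has been examined through linear analysis and computation \cite{laz,laz82,tpgd}. Kim \cite{kim} singles out as an open problem whether his profiles can be reached from smooth localized data. We know of no nonlinear stability result for a collapsing cavity in a compressible gas.

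The goal of this work is to prove that collapse occurs for an open set of radial data, and to find the rate which the dynamics selects.

\subsection{Stability of focusing flows}
More is known for other kinds of focusing. The smooth isentropic implosions of Merle, Rapha\"el, Rodnianski and Szeftel \cite{mrrs} are reached from sets of data of finite codimension. Cicortas, Rodnianski and Sandine \cite{crs} show that they are unstable to shock formation in norms below a regularity threshold. Radial stability has been proved by Chen, Shkoller and Vicol \cite{csv} for implosions whose pressure vanishes at the center, and by Cialdea \cite{cial} for Guderley's converging shock. None of these flows has a vacuum interface. Jang, Liu and Masmoudi \cite{jlm} construct gradient blowup at a vacuum boundary in one dimension, and Luo and Yang \cite{ly} construct collapsing toroidal cavities in an incompressible fluid.

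\subsection{Data with a physical vacuum}\label{data}
Fix $\nu>0$ and $\ell>0$, and set $s=r-r_0$. We let $\mathcal D_{\nu,\ell}$ denote the set of data, prescribed at $t=-1$, of the form
\beq\label{class}
r_0>0,\qquad \rho=s^\nu f_1(s),\qquad c^2=sf_2(s),\qquad u=f_3(s),
\eeq
where $f_i\in C^\infty[0,\infty)$, $f_1,f_2>0$, and the gas is uniform and at rest for $s\ge\ell$. The \emph{$C^k$ topology} on $\mathcal D_{\nu,\ell}$ is the one given by $r_0$ and the $C^k[0,\ell]$ norms of the $f_i$.

The linear vanishing of $c^2$ is the physical vacuum condition: the interface has a finite, non-zero acceleration. See \cite{cs,jm} for the local theory. The exponent $\nu$ records how the entropy behaves at the interface, since $p\rho^{-\gamma}$ is comparable to $s^{1-\nu(\gamma-1)}$. Isentropic data have $\nu=\frac1{\gamma-1}$. The flows of \cite{jt} have $\nu>\frac1{\gamma-1}$.

\section{Outline and main result}\label{outline}
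Throughout we use the abbreviations
\[\gamma_*=\tfrac n{n-1},\qquad \delta=m\gamma-n=m(\gamma-\gamma_*),\qquad N=2+n(\gamma-1)=\gamma+2+\delta.\]
When $\gamma>\gamma_*$ we work in one of three parameter ranges:
\begin{itemize}
\item[(I)] $n=3$, $\gamma\le\frac53$, and $\nu\ge\frac1{\gamma-1}$;
\item[(II)] $\delta\le\delta_0(n)$, with $\nu>0$ arbitrary;
\item[(III)] $\nu\ge\nu_0(n,\gamma)$, with $\gamma>\gamma_*$ arbitrary.
\end{itemize}
The positive constants $\delta_0$ and $\nu_0$ come from Section \ref{verify}.

\begin{theorem}\label{thm}
Let $n\ge2$, $\gamma>1$ and $\nu>0$. If $\gamma>\gamma_*$, assume one of {\em (I)--(III)}. Then there are $\ell$, $k$, and a non-empty $C^k$-open set $\mathcal O\subset\mathcal D_{\nu,\ell}$ with the following properties. If $\nu=\frac1{\gamma-1}$, then $\mathcal O$ contains isentropic data. For all data in $\mathcal O$, the cavity in the solution of \eqref{euler}--\eqref{bc} collapses at a finite time $T$. The flow is smooth up to the interface, in the sense of \eqref{class}, for $t<T$, and it is smooth at $t=T$ for $r>0$. As $t\uparrow T$, with $C>0$ depending on the data:
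\begin{enumerate}
\item[(i)] If $\gamma<\gamma_*$, then $|\dot r_0|\to C$.
\item[(ii)] If $\gamma=\gamma_*$, then
\[|\dot r_0|\sim C|\log(T-t)|^\theta,\qquad \theta=\frac{\nu+1}{(\gamma+2)(\nu+1)+n\gamma}.\]
\item[(iii)] If $\gamma>\gamma_*$, then $|\dot r_0|\sim C(T-t)^{\frac1\lambda-1}$, where $\lambda>1$ depends only on $n,\gamma,\nu$.
\end{enumerate}
In case {\em (iii)} there is a self-similar cavity flow with exponent $\lambda$, analytic across its sonic line, such that $\mathcal O$ is a neighborhood of data that agree with this flow on an arbitrarily large ball. Every solution from $\mathcal O$ converges to a rescaled copy of it, in the sense of \eqref{conv} below. As $r\downarrow0$,
\beq\label{final}
u(T,r)\sim-C_1r^{1-\lambda},\qquad c(T,r)\sim C_2r^{1-\lambda},\qquad \rho(T,r)\sim C_3r^{\kappa},
\eeq
where $C_i>0$ and $\kappa=\frac1\gamma(\nu+1)(N-2\lambda)-n$.
\end{theorem}

\begin{remark}
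For isentropic flow in 3-d the theorem covers all $1<\gamma\le\frac53$. Air falls under {\em (i)}. At $\gamma=\frac32$ we get $\theta=\frac15$. For a monatomic gas $1.062<\lambda<1.067$ (Section \ref{caseI}), and the density blows up along with $u$ and $c$. The shallow water system ($n=\gamma=2$, $\nu=1$) is critical: a dry disk closes with speed $\sim C|\log(T-t)|^{1/6}$.
\end{remark}

\begin{remark}
The theorem concerns radial perturbations that are small in a high norm. It makes no claim about non-radial perturbations, or about smallness in low norms as in \cite{crs}. Isentropic flow with large $\gamma$, including Hunter's model of water ($\gamma=7$), is not covered.
\end{remark}

For $\gamma>\gamma_*$ the proof needs a self-similar flow that satisfies three conditions, labeled (A)--(C). Section \ref{ss} derives the similarity ODEs and states (A). Section \ref{modes} states (B) and (C), and shows that they exclude all non-decaying modes except the two generated by symmetries. Section \ref{energy} provides energy estimates, valid for every $\gamma$, in which high derivatives are damped. Section \ref{conclude} proves the theorem, granted (A)--(C). Finally, Section \ref{verify} constructs profiles that meet (A)--(C) in the ranges (I)--(III).

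Several general ideas are borrowed. Damping of high derivatives, combined with compactness, is used in \cite{mrrs}. Weights that increase with the number of derivatives are used in \cite{jm}. Removing symmetry modes before attacking mode stability is the approach of \cite{cdg}, and the alternation of evolution and rescaling is in the spirit of \cite{brk}.

\section{Self-similar cavity flows}\label{ss}

\subsection{Lagrangian form}
Label the particles by $z\ge0$, where $\frac{z^{\nu+1}}{\nu+1}=\int_{r_0}^r\rho r^m\,dr$, and let $r(t,z)$ be their positions. Then
\beq\label{rhop}
\rho=\frac{z^\nu}{r^mr_z},\qquad p=K(z)z^{\nu+1}(r^mr_z)^{-\gamma},\qquad c^2=\gamma K(z)z(r^mr_z)^{1-\gamma},
\eeq
where $K$ is determined by the data. For data \eqref{class}, $z/s$ is a smooth positive function of $s$. Hence $r$, $r_t$, $K$ are smooth up to $z=0$, depend continuously on the data, and satisfy $r_z,K>0$. The problem \eqref{euler}--\eqref{bc} becomes $r_{tt}=-z^{-\nu}r^mp_z$, that is,
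\beq\label{lag}
r_{tt}=Kr^{-m(\gamma-1)}r_z^{-\gamma}\Big[\gamma z\Big(\frac{r_{zz}}{r_z}+\frac{mr_z}r\Big)-(\nu+1)-\frac{zK'}K\Big],\qquad z\ge0.
\eeq
The only boundary condition is smoothness at $z=0$. The equation is invariant under
\beq\label{scale}
r\mapsto a_1r(a_2t+t_0,a_3z),\qquad K\mapsto a_1^Na_2^2a_3^\gamma K(a_3z)\qquad(a_i>0).
\eeq

For a solution with $v:=-r_t>0$ we introduce
\[\pa_1=\frac rv\pa_t,\qquad \pa_2=\frac r{r_z}\pa_z,\qquad A=\pa_1\log v,\qquad B=\pa_1\log\frac{r_z}r=\pa_2\log\frac rv,\qquad Q=\frac{c^2}{v^2}.\]
Note that $\pa_1\log r=-1$ and $\pa_2\log r=1$. The formula for $c^2$ and the equation \eqref{lag} read, respectively,
\beq\label{frame}
\pa_1\log Q=(\gamma-1)(n-B)-2A,\qquad \gamma A=Q\,\pa_2\log p.
\eeq

\subsection{Similarity ODEs}
A self-similar flow has $K$ constant and
\beq\label{ansatz}
r=|t|^{1/\lambda}R(x),\qquad x=z|t|^{-\beta/\lambda},\qquad \gamma\beta=N-2\lambda\qquad(t<0).
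\eeq
Put $\mu=\lambda-1$, $W=\beta zr_z/r$ and $U=\lambda|t|v/r$. Then $U=1-W$ by \eqref{ansatz}. The variables of \cite{laz,jt} are $V=-U$ and $C=U\sqrt Q$. The interface is $W=0$, and the time of collapse is $W=1$. From the definitions,
\beq\label{dW}
\pa_1W=BW,\qquad \pa_2W=BU,\qquad \pa_1U=U(1+A)-\lambda.
\eeq
We use $W$ as independent variable ($'=\frac d{dW}$) and define $P(W)$, $E(W)$, $G(W)$ by
\beq\label{PE}
Q=WP,\qquad B=\lambda+UE,\qquad G=\gamma\beta+2WE.
\eeq
Then \eqref{dW} gives $A=\mu-WE$, and consequently
\beq\label{ids}
G=N-2-2A,\qquad B-1-A=E,\qquad G+2B=N+2E.
\eeq
Since $p\propto z^{\nu+1+\gamma}(r^nW)^{-\gamma}$ and $\pa_2\log z=\beta/W$, the relations \eqref{frame} become
\begin{align}
B(\gamma+WP'/P)&=G,\label{ode1}\\
\mu-WE&=P\big[\tfrac1\gamma(\nu+1)\beta-nW+\beta-UB\big].\label{ode2}
\end{align}
A subscript $j$ on a function of $W$ denotes its $j$th Taylor coefficient at $0$. Our first condition is:
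\begin{itemize}
\item[(A)] $\mu>0$, and \eqref{ode1}--\eqref{ode2} has a solution $P,E$, real analytic on $[0,1]$, with $E_0=\beta-\lambda>0$ and with $P>0$, $B>0$, $|P'/P|<1$ on $[0,1]$.
\end{itemize}

\begin{lemma}\label{profile}
Under {\em (A)} there is a solution $\bar r$ of the form \eqref{ansatz}, with constant $K=\bar K>0$, such that $R$ is analytic on $[0,\infty)$, $R(0)=1$ and $R_x>0$. Also, $\bar r=z^{1/\beta}\Phi(tz^{-\lambda/\beta})$, where $\Phi$ is analytic near $0$ and $\Phi(0)>0>\Phi'(0)$.
\end{lemma}
\begin{proof}
Define $x(W)$ and $R(W)$ by $(\log x)'=\beta/(BUW)$, $(\log R)'=1/(BU)$, and $x'(0)=R(0)=1$. Since $B(0)=\beta$, the map $W\mapsto x$ is an analytic diffeomorphism of $[0,1)$ onto $[0,\infty)$. The function \eqref{ansatz} then has the prescribed $W$, $B$ and $A$. For constant $K$ its ratio $c^2/v^2$ depends on $W$ only. By \eqref{frame}$_1$ and \eqref{ode1} this ratio solves the same first-order linear ODE as $WP$, so the two agree for one value $K=\bar K$. Now \eqref{ode2} is \eqref{frame}$_2$.

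Since $B(1)=\lambda$, the functions $x^{-\lambda/\beta}/U$ and $Rx^{-1/\beta}$ are analytic and positive at $W=1$. Together with $v=Ur/(\lambda|t|)$, this gives the statement about $\Phi$.
\end{proof}

Let $M=W/(U\sqrt Q)$ be the Mach number relative to the curves $x=\text{const}$. By (A),
\beq\label{mach}
M^2=\frac W{U^2P}\quad\text{increases from $0$ to $\infty$ on $[0,1)$, with positive derivative.}
\eeq
So there is exactly one sonic point $W_s$, where $M=1$.

\subsection{Strategy}
In the formal limit $\nu\to\infty$ the system \eqref{ode1}--\eqref{ode2} has, for every $\gamma$, the explicit solution
\[E=0,\qquad (\nu+1)P=\gamma\mu/\lambda,\qquad \mu=\delta/(\gamma+2).\]
It accelerates exactly when $\gamma>\gamma_*$. The functions $P$ and $E$ are also small when $\delta$ is small, and they are still moderately small for a monatomic gas. We therefore treat them as small power series in $W$. After the symmetry modes are removed, the eigenvalue problem is nearly triangular in the Taylor coefficients, and an $\ell^1$ estimate excludes all non-decaying modes at once. For $\gamma\le\gamma_*$ the role of $\bar r$ is taken by the pressureless flow $r=z-t$.

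\section{Mode stability}\label{modes}
In this section $\gamma>\gamma_*$, and $r,v,\dots$ refer to the flow $\bar r$ of Lemma \ref{profile}.

\subsection{Removing the symmetry modes}
The linearization of \eqref{lag} at fixed $K$ has the form
\beq\label{lin}
\varrho_{tt}=z^{-\nu}(z^\nu c^2r_z^{-2}\varrho_z)_z+\mathcal V(t,z)\varrho .
\eeq
Time translation and the scaling $ar(a^{-N/2}t,z)$ provide the solutions $v$ and $2r+Ntv$. Thus $\Theta=\varrho/v$ satisfies $(z^\nu v^2\Theta_t)_t=(z^\nu v^2c^2r_z^{-2}\Theta_z)_z$. We rewrite this equation and the identity $\Theta_{zt}=\Theta_{tz}$ using $z^\nu c^2/r_z=\gamma pr^m$ and \eqref{frame}:
\beq\label{sys0}
(\pa_1+1+3A)\pa_1\Theta=\big[Q(\pa_2+n-2B)+\gamma A\big]\pa_2\Theta,\qquad (\pa_1+B)\pa_2\Theta=(\pa_2-B)\pa_1\Theta .
\eeq
The scaling solution $\Theta_*=2r/v+Nt$ has $(\pa_1\Theta_*,\pa_2\Theta_*)=\frac rv(G,2B)$. We define $\chi$ and $\psi$ by
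\[\pa_1\Theta=\tfrac rvG\chi,\qquad \pa_2\Theta=\tfrac rv(2B\chi+\psi).\]
Since $\chi=1$, $\psi=0$ is a solution, no undifferentiated $\chi$ appears in the resulting system. By \eqref{ids} it is
\beq\label{sys1}
(\pa_1+E)\psi=G\pa_2\chi-2B\pa_1\chi,\qquad G\pa_1\chi=2BQ\pa_2\chi+\big[Q(\pa_2+n-B)+\gamma A\big]\psi .
\eeq

A \emph{mode} with exponent $\sigma\in\mathbb C$ is a non-zero solution $\varrho=r^{1-\sigma}\varphi(W)$ of \eqref{lin} with $\varphi$ analytic near $[0,W_s]$. The solutions $v$ and $2r+Ntv$ are modes with $\sigma=\lambda$ and $\sigma=0$, respectively.

For a mode, $\chi$ and $\psi$ are $r^{-\sigma}$ times functions of $W$, which we denote by the same letters. On these functions $\pa_1$ acts as $BW\frac d{dW}+\sigma$, and $\pa_2$ acts as $B\frac d{dW}-\pa_1$. With $h=BW\chi'+\sigma\chi$, the system \eqref{sys1} becomes
\begin{align}
BW\psi'+(\sigma+E)\psi&=GB\chi'-(N+2E)h,\label{m1}\\
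Gh&=\gamma A\psi+WP\big\{2B(B\chi'-h)+BU\psi'+(n-B-\sigma)\psi\big\}.\label{m2}
\end{align}

\subsection{Two further conditions}
For a radius $w>0$ and a power series $f$ let
\[\|f\|=\sum_{j\ge0}|f_j|w^j,\qquad [f]=\|f-f_0\|.\]
The series with $\|f\|<\infty$ form a Banach algebra $\mathcal A_w$. We require that, for some $w$,
\begin{itemize}
\item[(B)] $P$ and $H:=E/P$ belong to $\mathcal A_w$, $(1+w)^2\|P\|<w$, and $[B]<\beta$.
\end{itemize}
Next set $\vartheta=\mu/\beta$, $\omega=E_0+(\gamma+2)\mu$, and
\[b_1=\frac{\beta+[B]}{w(\beta-[B])},\qquad b_2=1+b_1,\qquad b_3=\frac1{\beta+\omega-[B]},\]
\[b_4=\|n-B+\omega-(\gamma+2\vartheta)H\|,\qquad b_5=\frac{w\,(b_1\|G\|+\|N+2E\|)}{\gamma\beta-[G]-2wb_2\|B\|\|P\|}.\]
The last condition is:
\begin{itemize}
\item[(C)] The denominator of $b_5$ is positive, and
\begin{align*}
q_0&:=b_5\|P\|\Big(1+\frac{2\vartheta\|B\|+b_4}\omega\Big)+(1+2\vartheta)\frac{[E]}\omega<1,\\
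q_1&:=\vartheta b_1b_3\|G\|+b_5\|P\|\big(b_2+b_3(2\vartheta b_2\|B\|+b_4)\big)+(1+2\vartheta)b_3[E]<1.
\end{align*}
\end{itemize}

\subsection{Absence of other modes}
\begin{lemma}\label{modestab}
Assume {\em (A)--(C)}. Up to constant factors, the only modes with $\operatorname{Re}\sigma\ge0$ are $v$ and $2r+Ntv$. If $\varrho_*$ is one of these and $\sigma$ is its exponent, then \eqref{lin} has no solution $\varrho_*\log r+r^{1-\sigma}\varphi(W)$ with $\varphi$ analytic near $[0,W_s]$.
\end{lemma}
\begin{proof}
By \eqref{sys0}, $\varphi$ solves a linear second-order ODE with coefficients holomorphic in $|W|<w$ and leading coefficient $B^2W(W-U^2P)$. By (B) and Rouch\'e's theorem, the only zeros of the latter in this disk are $0$ and $W_s$. As $\varphi$ is analytic near the segment that joins them, it extends holomorphically to the disk. So do $\chi$, $\psi$ and $h$, since $[G]<\gamma\beta$. The inequalities in (B) and (C) are strict, so after decreasing $w$ slightly we may assume that all norms below are finite.

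We use one elementary bound. Suppose that $\operatorname{Re}s\ge0$ and that $F-(BWf'+sf)$ is constant. Comparing Taylor coefficients gives $\sum_{j\ge1}(|\beta j+s|-j[B])|f_j|w^j\le[F]$. Hence
\beq\label{transport}
\|Bf'\|\le b_1[F],\qquad [f]\le\frac{[F]}{\beta+\operatorname{Re}s-[B]}.
\eeq

Evaluating \eqref{m2} at $W=0$ gives $h_0=\vartheta\psi_0$, so we may write $h=\vartheta\psi+Wf$. Put $\Psi=BW\psi'+(\sigma+\omega)\psi$. Since $N+2E_0=(\gamma+2)\beta$, the equations \eqref{m1}--\eqref{m2} take the form
\begin{align}
\Psi&=GB\chi'-(N+2E)Wf-(1+2\vartheta)(E-E_0)\psi,\label{m3}\\
Gf&=P\big\{2B(B\chi'-h)+B\psi'-\Psi+\big(n-B+\omega-(\gamma+2\vartheta)H\big)\psi\big\}.\label{m4}
\end{align}
Let $a=|\Psi_0|$ and $\tilde a=[\Psi]$. Then $|\psi_0|\le a/\omega$, and \eqref{transport} gives
\[[\psi]\le b_3\tilde a,\qquad \|B\psi'-\Psi\|\le a+b_2\tilde a,\qquad [h]\le\vartheta b_3\tilde a+w\|f\|,\]
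\[\|B\chi'\|\le b_1[h],\qquad \|B\chi'-h\|\le\vartheta a/\omega+b_2[h].\]
Inserting these in \eqref{m4} and \eqref{m3} yields
\[\big(\gamma\beta-[G]-2wb_2\|B\|\|P\|\big)\|f\|\le\|P\|\Big\{\Big(1+\frac{2\vartheta\|B\|+b_4}\omega\Big)a+\big(b_2+b_3(2\vartheta b_2\|B\|+b_4)\big)\tilde a\Big\},\]
\[a+\tilde a\le\vartheta b_1b_3\|G\|\tilde a+w\big(b_1\|G\|+\|N+2E\|\big)\|f\|+(1+2\vartheta)[E]\big(a/\omega+b_3\tilde a\big).\]
Thus $a+\tilde a\le q_0a+q_1\tilde a$. By (C) we get $\Psi=0$, and then $\psi=f=h=\chi'=0$.

If $\sigma\ne0$, it follows that $\chi=0$. Then $\Theta$ is constant and $\varrho$ is a multiple of $v$. If $\sigma=0$, then $\Theta-\chi\Theta_*$ is constant, and the constant vanishes by homogeneity.

Finally, consider a solution $\varrho_*\log r+r^{1-\sigma}\varphi$. As before, $\varphi$ extends to the disk. If $\varrho_*=v$, the logarithm disappears from $\pa_1\Theta$ and $\pa_2\Theta$. The argument above then shows that $\Theta$ is constant, which is impossible. If $\varrho_*=2r+Ntv$, the unknowns in \eqref{sys1} are of the form $\log r+\chi(W)$ and $\psi(W)$. Then \eqref{m1}--\eqref{m2} hold with $\sigma=0$ and $h=BW\chi'-1$. The bound \eqref{transport} allows for this constant, so again $h=0$. This contradicts $h_0=-1$.
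\end{proof}

\section{Energy estimates}\label{energy}

\subsection{Similarity coordinates}\label{coords}
We now treat all $\gamma$ together. If $\delta>0$, the reference flow $\bar r$ is that of Lemma \ref{profile}. If $\delta\le0$, it is $\bar r=z-t$, and we set $\lambda=\beta=1$, $\mu=0$, $R=1+x$ and $\bar K=1$. Write
\[t=-e^{-\lambda\tau},\qquad x=e^{\beta\tau}z,\qquad r=e^{-\tau}(R+\xi),\qquad K=\alpha(1+\zeta(z)),\quad\zeta(0)=0.\]
For $\delta>0$ we always take $\alpha=\bar K$ and put $\varpi=1$. For $\delta\le0$ the constant $\alpha\in(0,1]$ is a small parameter, and $\varpi=\alpha e^{\delta\tau}$. No constant below depends on this parameter.

Let $\bar a=\lambda^2\gamma\bar KR^{-m(\gamma-1)}R_x^{-\gamma-1}$ and $M^2=\beta^2x/\bar a$. For $\delta>0$ this agrees with \eqref{mach}. In all cases $M^2$ has positive derivative and tends to $\infty$. Fix $X\ge16$ so large that $M\ge2$ for $x\ge X/2$. If $\delta>0$ we require in addition that
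\beq\label{far}
\bar r\text{ is smooth},\quad \bar r,\bar r_z>0,\quad c/\bar r_z\le z/32\qquad\text{for } |t|\le1,\ z\ge X/8.
\eeq
Lemma \ref{profile} permits this, because $c/(z\bar r_z)=O(z^{-\lambda/\beta})$.

The formula $2\sqrt y=\int_0^x(x\bar a)^{-1/2}dx$ defines an analytic change of variable from $[0,X]$ onto an interval $[0,Y]$. In this variable
\beq\label{repulse}
D:=\pa_\tau+\beta x\pa_x=\pa_\tau+\Lambda\pa_y,\qquad \Lambda=\sqrt y\,M,\qquad 2\Lambda_y-\Lambda/y=2\sqrt y\,M_y\ge c_0>0,
\eeq
and $\Lambda/y$ is analytic and positive. Equation \eqref{lag} becomes a system for $\Xi=(\xi,\eta)$:
\beq\label{pde}
D\xi=\eta,\qquad D\eta=(1-\mu)\eta+\varpi\,(y\,a\,\xi_{yy}+f).
\eeq
Here $a$ and $f$ are smooth functions of $y$, $\xi$, $\xi_y$, $\zeta(e^{-\beta\tau}x)$ and the $y$-derivative of the last. When $\xi=\zeta=0$ we have $a=1$, and if $\delta>0$ also $f=0$. From \eqref{lag} we read off the identity
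\beq\label{structure}
\pa f/\pa\xi_y=(\nu+1)a\qquad\text{at }y=0.
\eeq

\subsection{Weighted norms}
In this section $\xi_j=\pa_y^j\xi$ and $\eta_j=\pa_y^j\eta$. Let
\[\|\Xi\|_k^2=\sum_{j=0}^k\int_0^Yy^{\nu+j}\big(\xi_j^2+\eta_j^2+\varpi y\,\xi_{j+1}^2\big)\,dy.\]
Integrating from $Y$ towards $0$ and using the Cauchy--Schwarz inequality shows that the $j$th integrand is bounded pointwise by $C\|\Xi\|_{j+1}^2$. Together with Rellich's theorem on $[y_1,Y]$, $y_1>0$, this shows that $\|\cdot\|_k$-bounded sets are precompact for $\|\cdot\|_{k-1}$. Applying this to $\xi$, $\eta$ and $\xi_y$ separately, we obtain for each $\epsilon>0$
\beq\label{ehrling}
\|\Xi\|_{k-1}\le\epsilon\|\Xi\|_k+C_\epsilon\|\Xi\|_0,
\eeq
uniformly in $\varpi$. Repeated integration of the pointwise bound gives
\beq\label{point}
|\xi_j|+|\eta_j|\le C\|\Xi\|_{k-1}\,y^{-(j-j_0)_+}\qquad(j\le k-2),\qquad j_0=\tfrac12(k-\nu-3).
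\eeq
We take $k\ge\nu+13$, so that $j_0\ge5$ and $\|\Xi\|_{k-1}$ controls the $C^5$ norm. We write $|\zeta|=\|\zeta\|_{C^{k+1}[0,X]}$. The size of the forcing in \eqref{pde} is measured by
\[\hh=|\zeta|\quad\text{if }\delta>0,\qquad \hh=\alpha\quad\text{if }\delta\le0.\]
Whenever data on $[0,X]$ must be continued beyond $X$, we use a fixed extension operator that preserves smoothness and is bounded in all $C^j$ and $H^j$ norms near $X$ \cite{see}.

\subsection{Damping of high derivatives}
\begin{lemma}\label{damp}
Let $k$ be sufficiently large. For each $L\ge1$ there are $\eps_L,C_L>0$ with the following property. If the data are smooth and $\|\Xi(0)\|_k+|\zeta|+\hh\le\eps_L$, then \eqref{pde} has a unique smooth solution on $[0,L]\times[0,Y]$. It satisfies $\|\Xi(\tau)\|_k\le C_L(\|\Xi(0)\|_k+\hh)$, and
\beq\label{LY}
\|\Xi(\tau)\|_k\le C\Big(e^{-2\tau}\|\Xi(0)\|_k+\|\Xi(\tau)\|_0+\int_0^\tau e^{-2(\tau-s)}\|\Xi(s)\|_0\,ds+\hh\Big)
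\eeq
with $C$ independent of $L$.
\end{lemma}
\begin{proof}
\emph{Differentiated equations.} Consider a smooth solution for which $\|\Xi\|_k$ and $|\zeta|$ are small. Differentiation of \eqref{pde} gives
\begin{align*}
(D+k\Lambda_y)\xi_k&=\eta_k+\dots,\qquad\qquad (D+(k+1)\Lambda_y)\xi_{k+1}=\eta_{k+1}+\dots,\\
(D+k\Lambda_y)\eta_k&=(1-\mu)\eta_k+\varpi y^{-\nu-k}\big(y^{\nu+k+1}a\,\xi_{k+1}\big)_y+\varpi y\,b\,\xi_{k+1}+\dots,
\end{align*}
where
\[b=(k-1)\frac{da}{dy}+\frac{\pa a}{\pa\xi_y}\,\xi_2+\frac1y\Big(\frac{\pa f}{\pa\xi_y}-(\nu+1)a\Big).\]
The total derivative $da/dy$ is $O(\|\Xi\|_k+|\zeta|)$. By \eqref{structure}, $b$ is therefore bounded independently of $k$, provided that the required smallness is allowed to depend on $k$.

We claim that the omitted terms are $O(\|\Xi\|_{k-1}+\hh)$ in the corresponding weighted $L^2$ norms. This is clear for the commutators with $\Lambda\pa_y$. Each remaining term is $\varpi$ times a smooth function of $y,\xi,\xi_1$ and derivatives of $\zeta$, times a product
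\[\xi_{j_1}\cdots\xi_{j_l},\qquad 2\le j_i\le k,\qquad \textstyle\sum(j_i-1)\le k+1.\]
If $l=0$, the term vanishes at $\xi=\zeta=0$ when $\delta>0$, and it is $O(\alpha)$ when $\delta\le0$. If $l\ge1$ and at most one $j_i$ exceeds $j_0$, we put the highest factor in $L^2$ and the others in $L^\infty$. If two or more exceed $j_0$, then all $j_i\le k-2$, and \eqref{point} bounds the product by $C\|\Xi\|_{k-1}^ly^{-\nu-6}$. This is square integrable against $y^{\nu+k}dy$. The claim follows.

\emph{Energy.} Let $\mathcal E=\int y^{\nu+k}(\xi_k^2+\eta_k^2+\varpi y\,a\,\xi_{k+1}^2)\,dy$. In $d\mathcal E/d\tau$ the terms of highest order cancel after an integration by parts. There is no boundary term at $0$. The one at $Y$ is
\[Y^{\nu+k}\big[-\Lambda(\xi_k^2+\eta_k^2+\varpi Ya\xi_{k+1}^2)+2\varpi Ya\,\eta_k\xi_{k+1}\big]\le0,\]
because $M(X)^2\ge\varpi a$. The transport terms multiply the integrand by $-k(2\Lambda_y-\Lambda/y)+O(1)$, and $\varpi$ is non-increasing. By \eqref{repulse},
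\[\frac{d\mathcal E}{d\tau}\le(C_0-c_0k)\mathcal E+C\sqrt{\mathcal E}\,\big(\|\Xi\|_{k-1}+\hh\big),\]
with $C_0$ independent of $k$. If $c_0k\ge C_0+6$, this and \eqref{ehrling} give \eqref{LY}.

\emph{Uniqueness.} The difference of two solutions solves a linear system whose coefficients are averages of those of the linearization of \eqref{pde}. The averages still satisfy \eqref{structure}, so the calculation above applies with $k=0$. It bounds the difference in $\|\cdot\|_0$ by its data and any source term. The same calculation gives finite speed of propagation.

\emph{Existence.} Return to the variables $(t,z)$, with $-1\le t\le-e^{-\lambda L}$, and extend the data to $[0,2X]$. Let $\mathsf w=z(2X-z)$. Write the equation for $\varrho=r-\bar r$ as $\varrho_{tt}=\alpha\mathcal F[\varrho]$, and replace it by
\[\varrho_{tt}=\alpha\big\{\phi\,\mathcal F[\varrho]+(1-\phi)\,\mathsf w^{-\nu}(\mathsf w^{\nu+1}\varrho_z)_z\big\}.\]
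Here $\phi$ is a cutoff equal to $1$ on $[0,X]$ and to $0$ near $2X$. This equation has the structure \eqref{structure} at both ends.

Project the data and the right-hand side, orthogonally in $L^2(\mathsf w^\nu dz)$, onto polynomials of degree at most $d$. Derivatives of Jacobi polynomials are Jacobi polynomials. Hence $\pa_z^k$ intertwines this projection with the orthogonal projection onto degree $d-k$ in $L^2(\mathsf w^{\nu+k}dz)$, and the projection drops out of the energy identity with weight $\mathsf w^{\nu+k}$. The estimates above, now without transport terms and with constants depending on $L$, bound the approximations by $C_L(\|\Xi(0)\|_k+\hh)$, uniformly in $d$. So for small data they exist on the whole time interval.

At each higher order the energy inequality is linear in the top energy, with the remaining terms controlled by the preceding order. All higher norms are therefore bounded too. A subsequence converges to a smooth solution, which we restrict to $x\le X$.
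\end{proof}

\subsection{Linear decay}
Let $\delta>0$, and let $\mathcal H^k$ be the completion of the smooth pairs in $\|\cdot\|_k$. The proof of Lemma \ref{damp} applies, with no smallness assumption and with $\hh=0$, to the linearization of \eqref{pde} at $\xi=\zeta=0$. It defines a strongly continuous semigroup $\mathcal S(\tau)$ on $\mathcal H^k$.

\begin{lemma}\label{decay}
Assume {\em (A)--(C)} and let $k$ be sufficiently large. There are $\varsigma\in(0,1)$ and a bounded projection $\Pi$ of $\mathcal H^k$ onto the span of the two symmetry modes such that
\[\|\mathcal S(\tau)(1-\Pi)\Xi\|_k\le Ce^{-\varsigma\tau}\|\Xi\|_k.\]
\end{lemma}
\begin{proof}
We use Hennion's theorem \cite{hen}: if a bounded operator satisfies $\|\mathcal S^jf\|\le Cq^j\|f\|+C_j\|f\|_*$ for all $j$, and the unit ball is precompact for the weaker norm $\|\cdot\|_*$, then its essential spectral radius is at most $q$. By \eqref{LY} and the estimate of order zero, it applies to $\mathcal S(1)$ with $q=e^{-2}$.

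Let $\Pi$ be the spectral projection of $\mathcal S(1)$ for the spectrum of modulus at least one. It has finite rank, it commutes with $\mathcal S(\tau)$, and the decay estimate holds. On its range $\mathcal S(\tau)$ is the exponential of a matrix whose eigenvalues $\sigma$ have $\operatorname{Re}\sigma\ge0$.

An eigenvector gives a solution $\xi=e^{\sigma\tau}\varphi(y)$. The ODE for $\varphi$ has analytic coefficients and leading coefficient $y(1-M^2)$. It has regular singular points at $0$ and at the sonic point. The Frobenius exponents are $0$ and $-\nu$ at the former. At the latter they are $0$ and $c_1-c_2\sigma$, with real constants $c_1$ and $c_2=-2\Lambda/(y-\Lambda^2)_y>0$. Since $\varphi$ is bounded, it is analytic at $0$. Near the sonic point $\varphi\in C^k$. For $k>c_1$ this excludes non-integer powers, logarithms, and different expansions on the two sides, so $\varphi$ is analytic there as well. The same reasoning applies to the inhomogeneous ODE solved by the second vector of a Jordan chain.

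By Lemma \ref{modestab}, the only eigenvectors are the symmetry modes, and there are no Jordan chains.
\end{proof}

\section{Concluding argument}\label{conclude}

\subsection{Renormalization}
A \emph{state} is a set of smooth Cauchy data $(r,r_t,K)$ at $t=-1$ on $[0,X]$, or equivalently a triple $(\Xi,\alpha,\zeta)$. Solving \eqref{pde} for a time $\tau$ and applying \eqref{scale} with $(a_1,a_2,a_3)=(e^\tau,e^{-\lambda\tau},e^{-\beta\tau})$ produces the state
\[\big(\Xi(\tau),\ \alpha e^{\min(\delta,0)\tau},\ \zeta(e^{-\beta\tau}\,\cdot\,)\big).\]
Since $\zeta(0)=0$, we have $|\zeta(e^{-\beta\tau}\,\cdot\,)|\le Ce^{-\beta\tau}|\zeta|$.

One \emph{step} consists of a normalization followed by evolution for a fixed time $L$. The normalization is a scaling \eqref{scale} that fixes $t=-1$ and has $a_i=1+O(\|\Xi\|_k)$. It increases $\|\Xi\|_k$ and $|\zeta|$ by at most a fixed factor. We write $(\Xi^j,\alpha_j,\zeta^j)$ for the state after $j$ steps.

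Undoing the scalings, the successive solutions fit together to a smooth solution of \eqref{lag}. A normalization may require extending the state slightly beyond $X$. This has no effect on the region $x\le\frac34X$, since both characteristics leave that region through its outer boundary.

\subsection{The case $\gamma>\gamma_*$}\label{super}
A preliminary scaling of $z$ makes $\alpha=\bar K$. We normalize with scalings that satisfy $a_1^Na_2^2a_3^\gamma=1$. Using $\beta z\bar r_z=\bar r-\lambda t\bar r_t$, we find that the corresponding first variation of $\bar r$ is
\[\dot a_1\bar r+\dot a_2(t+1)\bar r_t+\dot a_3z\bar r_z=\big(\dot a_1+\dot a_3/\beta\big)\big(\bar r+\tfrac N2tv\big)-\dot a_2v.\]
At $(t,z)=(-1,0)$ its value and time derivative are $\dot a_1$ and $-(\dot a_1+\dot a_2)/\lambda$. So these variations fill out the range of $\Pi$. We choose the scaling whose first variation is $-\Pi\Xi^j$. As $\|\Xi^j\|_k$ controls the $C^5$ norm, the normalized state is $(1-\Pi)\Xi^j+O(\|\Xi^j\|_k^2)$ in $C^1$.

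The ensuing solution $\Xi(\tau)$ solves the linearized system up to a source that is pointwise at most $C_L(\|\Xi^j\|_k^2+|\zeta^j|)$. The estimate of order zero and Lemma \ref{decay} give
\[\|\Xi(\tau)\|_0\le Ce^{-\varsigma\tau}\|\Xi^j\|_k+C_L\big(\|\Xi^j\|_k^2+|\zeta^j|\big).\]
By \eqref{LY} the same bound holds for $\|\Xi(\tau)\|_k$. Fixing $L$ large, we obtain
\[\|\Xi^{j+1}\|_k\le\tfrac14\|\Xi^j\|_k+C_L\big(\|\Xi^j\|_k^2+|\zeta^j|\big),\qquad |\zeta^{j+1}|\le\tfrac14|\zeta^j|.\]
If $\eps_0=\|\Xi^0\|_k+|\zeta^0|$ is small, the iteration continues indefinitely, and $\|\Xi^j\|_k+|\zeta^j|=O(2^{-j}\eps_0)$.

The products of the normalizing factors therefore converge. The total scaling in step $j$ is
\[(a_1^j,a_2^j,a_3^j)=\big(e^{jL}\bar a_1,\ e^{-\lambda jL}\bar a_2,\ e^{-\beta jL}\bar a_3\big),\qquad \bar a_i>0,\]
up to factors $1+O(2^{-j}\eps_0)$. This step lasts for the physical time $a_2^j(1-e^{-\lambda L})$. So the steps accumulate at a finite time $T$, and in the variables of step $j$ the time $T$ is $t=O(2^{-j}\eps_0)$. It follows that
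\beq\label{conv}
(T-t)^{-1/\lambda}\,r\big(t,(T-t)^{\beta/\lambda}x\big)\longrightarrow a\,R(a'x)\qquad\text{as }t\uparrow T,
\eeq
for constants $a,a'$ close to $1$. The convergence is in $C^2[0,X/2]$, an interval that contains the sonic point, and the error is bounded by a positive power of $T-t$. The rescaled velocity converges in the same way. At $x=0$ this gives the rate in (iii).

\subsection{The case $\gamma\le\gamma_*$}
Here we normalize so that $r=1$, $r_t=-1$ and $r_z+r_{tz}=1$ at $(t,z)=(-1,0)$. The required factors are $(a_1,a_2,a_3)=(1/r,\,r/v,\,r/I)$, where $I=r_z+\pa_1r_z$ and all quantities are evaluated at $z=0$. The normalized value of $\alpha$ is
\beq\label{alpha}
\tilde\alpha=K(0)\,r^{-\delta}v^{-2}I^{-\gamma}.
\eeq

Let $\eps_j=\|\Xi^j\|_k+|\zeta^j|$. During step $j$ we have $r_{tt}=O(C_L\alpha_j)$ in $C^1$, by \eqref{lag} and Lemma \ref{damp}. Up to an error of this size, $r$ therefore equals
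\[r(-1,z)+(1+t)r_t(-1,z)=|t|+z+O(\eps_j)\big(|t|z+z^2\big).\]
The equality uses the normalization, and it may be differentiated once. For $z\le X|t|$ it gives $\|\Xi(\tau)\|_0\le Ce^{-\tau}\eps_j+C_L\alpha_j$. By \eqref{LY}, with $L$ large,
\beq\label{iter}
\eps_{j+1}\le\tfrac14\eps_j+C_L\alpha_j,\qquad \alpha_{j+1}=e^{\delta L}\big(1+O(\eps_j)\big)\alpha_j.
\eeq

If $\delta<0$ we take $L$ so large that also $e^{\delta L}\le\frac14$. Then $\eps_j$ and $\alpha_j$ are $O(2^{-j}(\eps_0+\alpha_0))$. The last paragraph of Section \ref{super} applies with $\lambda=1$ and proves (i).

If $\delta=0$, we regard $\tilde\alpha$ in \eqref{alpha} as a function of time. It is invariant under \eqref{scale}, and comparable to $\alpha_j$ during step $j$. We have
\[\pa_1\log\tilde\alpha=-2A-\gamma\,\frac{\pa_1I}I,\qquad \pa_1I=\frac{r^2}{v^2}\,r_{ztt}-A\,\pa_1r_z.\]
Evaluate these in the variables normalized at the time in question, and let $\eps=O(\eps_j+\alpha_j)$ be the size of that state. At $z=0$, each of $r_z-1$, $r_{tz}$, $r_{zz}$ and $K'/K$ is $O(\eps)$. Since $m(\gamma-1)=1$ and $m\gamma=n$, equation \eqref{lag} and its $z$-derivative give
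\[A=-r_{tt}=\tilde\alpha\big(\nu+1+O(\eps)\big),\qquad r_{ztt}=\tilde\alpha\big(\nu+1+n+O(\eps)\big).\]
Along the interface $\pa_1=d/ds$, where $s=-\log r_0$. Therefore
\beq\label{crit}
\frac d{ds}\frac1{\tilde\alpha}=\Gamma+O(\eps),\qquad \Gamma=(\gamma+2)(\nu+1)+n\gamma.
\eeq

In particular $\tilde\alpha$ decreases as long as $\eps$ is small. By \eqref{iter}, $\eps$ then stays small, and the iteration continues indefinitely. Each step increases $s$ by about $L$. So \eqref{crit} gives $\alpha_j=O(1/j)$, and \eqref{iter} gives $\eps=O(1/s)$. Using \eqref{crit} once more,
\[\frac1{\tilde\alpha}=\Gamma s+O(\log s),\qquad \frac d{ds}\log v=A=\frac{\nu+1}{\Gamma s}+O\Big(\frac{\log s}{s^2}\Big).\]
Hence $|\dot r_0|=v\sim Cs^\theta$. Thus $r_0$ reaches $0$ at a finite time $T$, and $s\sim|\log(T-t)|$. This proves (ii). As $v$ is increasing, we also have $T-t\le r_0/v$.

\subsection{The flow away from the cavity}
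So far the solution is known in a shrinking region next to the interface. At each time $t_*<T$ its rescaled state is close to that of $\bar r$ on $[0,\frac34X]$. In the rescaled variables $T$ lies before $t=1$. Consider there the trapezoid
\[-1\le t\le1,\qquad \tfrac X8+\tfrac X{16}(1+t)\le z\le\tfrac{3X}4-\tfrac X{16}(1+t).\]
It contains $[-1,1]\times[\frac X4,\frac X2]$ and stays away from the vacuum. The flow $\bar r$ is smooth on it. Its sides move faster than sound, by \eqref{far} if $\delta>0$, and because $\alpha$ is small if $\delta\le0$.

The usual energy estimates for \eqref{lag}, namely those of Lemma \ref{damp} without weights, are uniform in $\alpha$. They give a smooth solution on the trapezoid, whose $C^2$ distance from $\bar r$ is $O(\|\Xi\|_k+\hh)$. Each trapezoid is a domain of determinacy, so these solutions agree with one another and with the inner solution. As $t_*$ runs from $-1$ to $T$, the trapezoids and the inner region cover all $(t,z)$ with $t\le T$ and $0<z\le X/4$.

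For $\delta>0$ we conclude that $r$, $r_z$ and $r_t$ at $(T,z)$ are asymptotic, as $z\downarrow0$, to those of a rescaled copy of $z^{1/\beta}\Phi(tz^{-\lambda/\beta})$ at $t=0$. By \eqref{rhop} this gives \eqref{final}.

It remains to choose the data for large $z$. Take the data of $\bar r$ at $t=-1$, with $K\equiv\alpha$. On $\ell/2\le r\le\ell$, use a fixed cutoff function of $r/\ell$ to interpolate $u$ to $0$, and $\log\rho$ and $\log p$ to their values at $r=\ell$. The result belongs to $\mathcal D_{\nu,\ell}$, and it is isentropic if $\nu=\frac1{\gamma-1}$.

If $\delta>0$, rescale lengths by $\ell$, times by $\ell^\lambda$, and densities by $\ell^\kappa$. By Lemma \ref{profile}, the rescaled data on $r\ge\frac14$ are bounded in $C^\infty$, with $\rho$ and $p$ bounded below, uniformly for large $\ell$. So the modified part of the flow stays smooth, and stays in $r\ge\ell/3$, for a time of order $\ell^\lambda$. If $\delta\le0$, the pressureless flow with these data is smooth for $z\ge X/8$ and $t\le1$, since $u_r=O(1/\ell)$. The same is then true for small $\alpha$.

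In either case, for $\ell$ large, the flow is smooth on $\{-1\le t\le1,\ z\ge\frac X8+\frac X{16}(1+t)\}$. By continuous dependence this persists for nearby data. We let $\mathcal O$ be a small $C^{k+2}$ neighborhood of the data just built, and rename $k+2$ as $k$. Granted (A)--(C), Theorem \ref{thm} is proved.

\section{Parameter ranges verifying conditions (A)--(C)}\label{verify}

\subsection{A fixed point problem}
Let $\delta>0$. For a power series $f$ put $f^\flat=(f-f_0)/W$ and $\av f=\frac1W\int_0^Wf$. Thus $\av$ multiplies $f_j$ by $\frac1{j+1}$.

Let $H,g\in\mathcal A_w$ have real coefficients, with $H_0>0$. Determine $\mu\in(0,\frac\delta{\gamma+2})$ from
\beq\label{params}
(\gamma+2)\mu+\gamma E_0=\delta,\qquad E_0=P_0H_0,\qquad P_0=\frac{\gamma\mu}{(\nu+1)\beta},\qquad \gamma\beta=n(\gamma-1)-2\mu.
\eeq
The left side of the first equation increases with $\mu$, so there is exactly one solution. That equation is equivalent to $\beta=\lambda+E_0$. Provided $\|P_0W\av g\|<1$, set
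\[P=\frac{P_0}{1-P_0W\av g},\qquad E=PH,\qquad B=\lambda+UE,\qquad J=n-\lambda+(U^2E)^\flat,\]
and define a map $(H,g)\mapsto(\hat H,\hat g)$ by
\beq\label{map}
(\beta+\delta\av)\hat g=F:=(\gamma+2)J-\gamma H^\flat-(B-\beta)g,\qquad \hat H=J-\mu\av\hat g.
\eeq

A fixed point solves the similarity ODEs for $|W|<w$. Indeed, \eqref{ode2} reads $\mu-WE=P(\mu/P_0-WJ)$, which is $H=J-\mu\av g$. Next, $P'/P=Pg$ and $E^\flat/P=H^\flat+E_0\av g$. So \eqref{ode1} reads
\[Bg=(\gamma+2)H-\gamma H^\flat-\gamma E_0\av g.\]
Substituting for $H$ and using \eqref{params} turns this into the first equation of \eqref{map}.

In each range we shall give a convex set $\mathcal K$, defined by non-strict bounds on norms and constant terms, that is mapped into itself and on which $\|P_0W\av g\|\le\frac12$. Such a set is compact for locally uniform convergence in $|W|<w$, and the map is continuous in that topology. The Schauder--Tychonoff theorem then provides a fixed point.

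\subsection{The range (I)}\label{caseI}
Take $w=\frac12$ and set $s=12\delta/N\in(0,1]$, so that $\delta=7s/(24-3s)$. Let
\[\mathcal K:\qquad \tfrac43\le H_0\le2,\qquad [H]\le\tfrac15,\qquad |g_0|\le5.7/s,\qquad [g]\le1.7.\]

\emph{Bounds on $\mathcal K$.} We have $(\gamma+2)\beta=N+2E_0$, $\gamma+2=N-\delta$, and $\gamma/N\ge\frac5{12}$. So \eqref{params} gives
\beq\label{n1}
\beta\ge\frac{12}{12-s},\qquad \vartheta\le\frac{s-5E_0}{12},\qquad \mu\le\frac{s-5E_0}{11},\qquad \frac{\beta+\delta}s\ge\frac{47}{33}.
\eeq
The hypothesis on $\nu$ means that $P_0\le(\gamma-1)\vartheta\le\frac23\vartheta$. Hence $P_0\le s/(18+5H_0)$, and so $P_0\le\frac3{74}s$ and $E_0\le\frac s{14}$. Then $\|P_0W\av g\|\le\frac3{148}(5.7+0.85)<0.133$, which gives $[P]\le0.154P_0$.

Now use $[E]\le[P]H_0+\|P\|[H]$, $[B]\le[E]+\frac12\|E\|$, and $J=2-\mu+E^\flat-2E+WE$. We find
\beq\label{n2}
\|P\|\le0.047s,\quad [E]\le0.0204s,\quad \|E\|\le0.092s,\quad [B]\le0.0665s,\quad [J]\le4[E]+\tfrac12\|E\|\le0.128.
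\eeq
The same inequalities give $[E]\le\frac13E_0$, and hence $[B]\le E_0$ and $|E_1|\le\frac23E_0$. Therefore
\beq\label{n3}
1.75\le2-\mu-\tfrac83E_0\le J_0\le2-\mu-\tfrac43E_0.
\eeq

\emph{Invariance of $\mathcal K$.} By \eqref{n2},
\[[F]\le\tfrac{11}3(0.128)+\tfrac53(0.4)+0.0665(7.4)\le1.63.\]
Thus $[\hat g]\le1.63$ and $[\hat H]\le[J]+\frac\vartheta2[F]\le0.196$.

By \eqref{n3} and $|H_1|\le0.4$ we have $5.45\le F_0\le8$. Also $\beta+\delta\le1+\frac1{11}+\frac1{14}+\frac13<1.5$. So $\hat g_0=F_0/(\beta+\delta)$ lies in $[3.6,\,5.7/s]$. Since $\mu\le s(1-5E_0)/11$,
\beq\label{n4}
1.39\le2-\tfrac83E_0-\tfrac{6.7}{11}(1-5E_0)\le\hat H_0\le2-\tfrac43E_0-4.6\mu.
\eeq
So $\mathcal K$ is invariant. From now on $(H,g)$ is a fixed point.

\emph{Conditions {\em (A)} and {\em (B)}.} Condition (B) follows from \eqref{n2}. On $[0,\frac12]$ we have $P,B>0$ and $|P'/P|=|Pg|\le0.35$. For $\frac12\le W\le1$ we continue the solution by writing \eqref{ode1}--\eqref{ode2} as
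\beq\label{cont}
E=\frac{P\big((n-\lambda)W-E_0\big)-\mu(P/P_0-1)}{W-U^2P},\qquad B\,\frac{P'}P=\Big(\gamma+2-\frac\gamma W\Big)E+\frac{\gamma E_0}W.
\eeq
As long as $\frac12\le P/P_0\le2$, the denominator is at least $W-0.021$, and the numerator lies between $-0.091$ and $0.164W+0.046$. Then $|E|\le0.27$, $B\ge0.865$, and $|P'/P|\le0.91$. At $W=\frac12$ we have $|P/P_0-1|\le0.154$. So $P/P_0$ remains in $[0.53,1.83]$, the ODE is regular up to and including $W=1$, and (A) holds.

\emph{Condition {\em (C)}.} From \eqref{n1}, \eqref{n2}, $s/\beta\le\frac{11}{12}$ and $\gamma>\frac32$ we get
\[\frac{[B]}\beta\le0.061,\qquad b_1\le2.26,\qquad b_2\le3.26,\qquad 2\vartheta\|B\|\le0.2,\qquad 1+2\vartheta\le\tfrac76,\]
\[\frac{[G]}{\gamma\beta}\le0.057,\qquad \frac{w\|N+2E\|}{\gamma\beta}\le1.18,\qquad \frac{2wb_2\|B\|\|P\|}{\gamma\beta}\le0.109.\]
Hence the denominator of $b_5$ is positive, and
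\[b_5\le\frac{1.13(1.057)+1.18}{1-0.057-0.109}\le2.85.\]
The constant term of the series in $b_4$ is $2+(\gamma+1)\mu-(\gamma+2\vartheta)H_0$. It is at most $(\gamma+1)\mu<1$. By \eqref{n4} and the identity $2\gamma-2=1+(\gamma+2)\mu+\gamma E_0$, its negative is at most
\[1+(5-4.6\gamma)\mu-\tfrac13\gamma E_0\le1.\]
So $b_4\le1+[B]+\frac{11}6[H]\le1.44$.

Next, $\omega\ge E_0+N\vartheta\ge P_0(H_0+6)$, because $N/(\gamma-1)\ge6$. This gives $\|P\|/\omega\le0.158$ and $[E]/\omega\le\frac1{12}$. Finally, $[B]\le E_0$ gives $b_3\le1/(1+\mu+\omega)$. Therefore
\[\mu b_3\le\frac\mu{1+4.5\mu}\le0.065,\qquad \|P\|b_3\le\frac{\|P\|}{1+\|P\|/0.158}\le0.037.\]
Altogether,
\begin{align*}
q_0&\le2.85\,\big(0.047+0.158(1.64)\big)+\tfrac7{72}<0.98,\\
q_1&\le2.26(1.057)\tfrac53(0.065)+2.85\,\big(0.047(3.26)+0.037(0.652+1.44)\big)+\tfrac76(0.0204)<0.95.
\end{align*}

For $\gamma=\frac53$ and $\nu=\frac32$, \eqref{params} reads $1=11\mu+\frac{25\mu H_0}{9(1-\mu)}$, and \eqref{n4} gives $1.39\le H_0\le1.64$. It follows that $0.062<\mu<0.067$ and $\kappa=-3\mu<0$, as stated in Section \ref{outline}.

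\subsection{The range (II)}
Take $w=\frac12$ and $\mathcal K=\{\|H-m\|\le\frac12,\ \|g\|\le4n\}$, and let $\delta\downarrow0$. The following bounds are uniform in $\nu>0$.

On $\mathcal K$ the quantities $\mu$, $\|P\|$ and $\|E\|$ are $O(\delta)$. Hence $\|\hat g\|\le4m+2+O(\delta)$ and $\hat H=m+O(\delta)$, so $\mathcal K$ is invariant. At a fixed point $H=m+O(\delta)$ and $[P],[E]=O(\delta P_0)$. Condition (B) is clear. Condition (A) follows from \eqref{cont}, whose right-hand sides are now $O(\delta)$.

For (C) we have $q_1=O(\delta)$ and
\[b_4=1+O(\delta),\qquad b_5=\frac{3\gamma+2}{2\gamma}+O(\delta),\qquad \frac\omega{P_0}\ge m+\frac{\gamma+2}\gamma+O(\delta).\]
Consequently
\[q_0\le\frac{3\gamma_*+2}{2(n+\gamma_*+2)}+O(\delta)\le\frac23+O(\delta).\]
So (A)--(C) hold for $\delta\le\delta_0(n)$.

\subsection{The range (III)}
Fix $\gamma>\gamma_*$, take $w=2$, and put
\[\lambda_\infty=\frac N{\gamma+2},\qquad H_\infty=\frac{(n-\lambda_\infty)\lambda_\infty}{\lambda_\infty+\delta}.\]
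Here $n-\lambda_\infty=\frac{3n-2}{\gamma+2}>0$. Let $\mathcal K=\{\|H-H_\infty\|\le\frac12H_\infty,\ \|g\|\le3n+\gamma H_\infty\}$.

As $\nu\to\infty$ we have, uniformly on $\mathcal K$, that $\|P\|,\|E\|\to0$, $\mu\to\frac\delta{\gamma+2}$, and $\beta,\lambda\to\lambda_\infty$. Thus $\|\hat g\|\le3n-2+\gamma H_\infty+o(1)$, and
\[\hat H=H_\infty+\frac{\gamma\delta}{\gamma+2}\,\av(\lambda_\infty+\delta\av)^{-1}H^\flat+o(1).\]
The operator acting on $H^\flat$ has norm less than $1$, and $\|H^\flat\|\le\frac14H_\infty$. So $\mathcal K$ is invariant for large $\nu$.

Since $w>1$, conditions (A) and (B) follow at once. Finally $\omega\to\delta$, so that
\[q_0\to0,\qquad q_1\to\frac{\gamma\delta}{2(\gamma+2)(\lambda_\infty+\delta)}<\frac12.\]
So (A)--(C) hold for $\nu\ge\nu_0(n,\gamma)$. This completes the proof of Theorem \ref{thm}.

\begin{thebibliography}{99}
\bibitem{brk} J. Bricmont and A. Kupiainen, \emph{Universality in blow-up for nonlinear heat equations}, Nonlinearity 7 (1994).
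\bibitem{bk} K. V. Brushlinskii and Ya. M. Kazhdan, \emph{On auto-models in the solution of certain problems of gas dynamics}, Russian Math. Surveys 18 (1963).
\bibitem{csv} J. Chen, S. Shkoller and V. Vicol, \emph{Smooth and stable Euler implosions}, arXiv:2605.00808.
\bibitem{cial} G. Cialdea, \emph{Nonlinear stability of the Guderley imploding shock wave in radial symmetry}, arXiv:2610.01690.
\bibitem{crs} S. Cicortas, I. Rodnianski and E. Sandine, \emph{Instability of self-similar implosions for the compressible Euler equations}, arXiv:2611.07762.
\bibitem{cdg} O. Costin, R. Donninger and I. Glogi\'c, \emph{Mode stability of self-similar wave maps in higher dimensions}, Comm. Math. Phys. 351 (2017).
\bibitem{cs} D. Coutand and S. Shkoller, \emph{Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum}, Arch. Ration. Mech. Anal. 206 (2012).
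\bibitem{hen} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).
\bibitem{hun60} C. Hunter, \emph{On the collapse of an empty cavity in water}, J. Fluid Mech. 8 (1960).
\bibitem{hun63} C. Hunter, \emph{Similarity solutions for the flow into a cavity}, J. Fluid Mech. 15 (1963).
\bibitem{jlm} J. Jang, J. Liu and N. Masmoudi, \emph{Gradient blowup of smooth vacuum solutions to 1D compressible Euler equations}, arXiv:2605.00407.
\bibitem{jm} J. Jang and N. Masmoudi, \emph{Well-posedness of compressible Euler equations in a physical vacuum}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{jt} H. K. Jenssen and C. Tsikkou, \emph{Non-isentropic cavity flow for the multi-d compressible Euler system}, Nonlinearity 39 (2026); arXiv:2509.16435.
\bibitem{kim} J. Kim, \emph{On smooth self similar solution to compressible Euler equation with physical vacuum}, arXiv:2608.30443.
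\bibitem{laz} R. B. Lazarus, \emph{Self-similar solutions for converging shocks and collapsing cavities}, SIAM J. Numer. Anal. 18 (1981).
\bibitem{laz82} R. B. Lazarus, \emph{One-dimensional stability of self-similar converging flows}, Phys. Fluids 25 (1982).
\bibitem{ly} T. Luo and S. Yang, \emph{Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow}, arXiv:2610.23605.
\bibitem{mrrs} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. 196 (2022).
\bibitem{see} R. T. Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. 15 (1964).
\bibitem{tpgd} L. P. Thomas, V. Pais, R. Gratton and J. Diez, \emph{A numerical study on the transition to self-similar flow in collapsing cavities}, Phys. Fluids 29 (1986).
\end{thebibliography}

\end{document}
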